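\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vp}{\mathbf{p}}
\newcommand{\vn}{\mathbf{n}}
\newcommand{\vH}{\mathbf{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\so}{\mathfrak{so}}
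\newcommand{\ve}{\varepsilon}

\title[Minimal hypersurfaces of arbitrary topology up to one-handles]{Immersed minimal hypersurfaces in the sphere with arbitrary topology up to one-handles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed immersed hypersurface of the round sphere $\bS^{n+1}$, $n\geq 3$, can be made minimal by adding one-handles. If $M^n$ immerses in $\bS^{n+1}$, then $M\#\ell(\bS^1\times\bS^{n-1})$ immerses minimally for all large $\ell$, approximating the given immersion outside a set of small volume. If $M$ bounds an immersed mean convex domain, the minimal hypersurface is Alexandrov embedded. In particular, every closed orientable three-manifold is a connected summand of an Alexandrov embedded minimal hypersurface of $\bS^4$, and every finitely presented group is a free factor of the fundamental group of one in $\bS^5$. No symmetry is imposed.
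\end{abstract}

\maketitle

\section{Introduction}

We determine the diffeomorphism types of closed immersed minimal hypersurfaces of $\bS^{n+1}$, for every $n\geq3$, up to connected sum with copies of $\bS^1\times\bS^{n-1}$. The answer is that minimality imposes no restriction. Our construction starts from an arbitrary immersion, holds it in equilibrium by many small necks, and carries the forces of these necks through a network of rotational minimal hypersurfaces.

Lawson~\cite{Law} showed that every closed surface other than $\bR\mathbb P^2$ immerses minimally in $\bS^3$, and that the orientable ones embed minimally. Much less is known in higher dimensions. Carlotto and Schulz~\cite{CS} point out that no characterization is available of the manifolds that occur as minimal hypersurfaces of spheres, whether embedded or immersed. Hsiang asked for new topological types of embedded examples in $\bS^4$, and whether arbitrary connected sums of products of spheres occur~\cite[Problems 3 and 6]{Hsi}.

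The known constructions with controlled topology use a group action or an isoparametric foliation. Reduction to an ODE, following Hsiang and Lawson~\cite{HL}, gives certain products of spheres~\cite{CS,FT1}, products of isoparametric hypersurfaces with a circle~\cite{LW,FT2}, and the sphere bundles over focal manifolds of Firester and Tsiamis~\cite{FT2}, whose work is our starting point. Equivariant doubling and min-max give connected sums of copies of $\bS^1\times\bS^{n-1}$~\cite{KZ,Ko} and Seifert fibered hypersurfaces of $\bS^4$~\cite{Wan}. In each case the symmetry dictates the topology. Our first theorem prescribes it.

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $n\geq3$, let $f:M\to\bS^{n+1}$ be a smooth immersion, and let $\eta>0$. For every sufficiently large integer $\ell$, there is a minimal immersion
\[
F:M\#\ell(\bS^1\times\bS^{n-1})\longrightarrow\bS^{n+1}.
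\]
The handles are attached inside disjoint balls of $M$ whose diameters and total volume are less than $\eta$, and $\|F-f\|_{C^1}<\eta$ outside these balls.
\end{theorem}

An orientable manifold immerses in codimension one exactly when it is stably parallelizable~\cite{Hir1}. Up to one-handles, the orientable minimal hypersurfaces of $\bS^{n+1}$ are therefore precisely the stably parallelizable $n$-manifolds. For instance, $M$ may be any exotic sphere.

A closed immersed hypersurface is \emph{Alexandrov embedded} if the immersion extends to an immersion of a compact $(n+1)$-manifold that it bounds. This is a substantial condition: in $\bS^3$, it forces a minimal torus to be rotationally symmetric~\cite{Bre}. An immersed domain with minimal boundary becomes strictly mean convex when its boundary is pushed slightly inward. Our second theorem is a converse.

\begin{theorem}\label{thm:alexandrov}
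Let $n\geq3$, and let $\Omega^{n+1}$ be a compact connected manifold with connected boundary, immersed in $\bS^{n+1}$ so that $\partial\Omega$ is strictly mean convex. For every sufficiently large $\ell$, the boundary connected sum $\Omega\,\natural\,\ell(\bS^1\times\bD^n)$ admits an immersion in $\bS^{n+1}$ with minimal boundary.
\end{theorem}

\begin{corollary}\label{cor:topology}
The following occur as closed, Alexandrov embedded minimal hypersurfaces of $\bS^{n+1}$, for all sufficiently large $\ell$.
\begin{enumerate}[(i)]
\item For $n=3$, the manifold $M\#\ell(\bS^1\times\bS^2)$, where $M$ is any closed connected orientable three-manifold.
\item For each $n\geq4$, a manifold whose fundamental group is the free product of any given finitely presented group with the free group of rank $\ell$.
\item For each $n\geq3$, the manifold $M\#\ell(\bS^1\times\bS^{n-1})$, where $M$ is any connected sum of products $\bS^{p}\times\bS^{n-p}$, with $1\leq p\leq n-1$ varying from summand to summand.
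\item For $n\geq\max\{3,2k+1\}$, a manifold that retracts onto any given finite connected simplicial complex of dimension $k$.
\end{enumerate}
\end{corollary}

Thus hyperbolic manifolds and homology spheres are prime factors of minimal hypersurfaces of $\bS^4$, and a minimal hypersurface of $\bS^5$ can have a fundamental group with unsolvable word problem. Part $(iii)$ answers the Alexandrov embedded version of Hsiang's question on connected sums, up to one-handles. Our hypersurfaces have self-intersections, so we do not settle his question in its embedded form. We also give no bound on $\ell$.

The proof has three steps. We first cancel the mean curvature of $f$ by attaching many half-infinite ends, each asymptotic to one of Otsuki's rotational hypersurfaces. The flux of such an end is a simple bivector, which we regard as a force acting along a great circle, and these forces sum to zero. Next, we resolve them through a rigid framework whose junctions are minimal hypersurfaces with three ends. One condition then remains on each edge of the framework, namely that two ends with the same axis be in phase. Since one period of an Otsuki hypersurface is generically an irrational rotation along its axis, we can meet this condition by letting the edge wind many times around the sphere.

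\begin{remark}
Several of our tools come from earlier gluing constructions. Many small necks are used to hold non-minimal sheets in the doublings of Kapouleas--Yang~\cite{KY} and Butscher--Pacard~\cite{BP}. Balanced graphs with long Delaunay edges go back to Kapouleas~\cite{Kap}; see~\cite{BK} for higher dimensions. Our analysis of a single end follows Mazzeo--Pacard~\cite{MP} and Fakhi--Pacard~\cite{FP}. The Lagrangian deformation theory is that of Mazzeo--Pollack--Uhlenbeck and Kusner--Mazzeo--Pollack~\cite{MPU,KMP}, and end-to-end gluing is due to Ratzkin~\cite{Rat} and Jleli--Pacard~\cite{JP}. The new ingredients are the suspension of an arbitrary immersion from its ends, a rigid network that absorbs the resulting forces, and the use of recurrence to close that network.
\end{remark}

\section{Preliminaries}

Throughout, $n\geq3$ and $\alpha\in(0,1)$ are fixed, and $\varpi:=|\bS^{n-1}|$. A compact immersed hypersurface $D$ of $\bS^{n+1}\subset\bR^{n+2}$, with mean curvature vector $\vH$ and outward conormal $\vn$, satisfies
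\begin{equation}\label{eqn:flux}
\int_{\partial D}x\wedge\vn=\int_D x\wedge\vH .
\end{equation}

\subsection{The Otsuki hypersurfaces}

An orthonormal pair $(\va,\vb)$ in $\bR^{n+2}$ determines the \emph{Killing chart}
\[
(t,y)\longmapsto\sqrt{1-|y|^2}\,(\cos t\,\va+\sin t\,\vb)+y,\qquad y\perp\va,\vb,\quad |y|<1,
\]
in which $\partial_t$ is a Killing field. Let $\tau=\ve^{n-1}\sqrt{1-\ve^2}$, with $\ve>0$ small. For $p=(\tau,\va,\vb)$, the \emph{Otsuki hypersurface}~\cite{Ots} $O_p$ is the minimal immersion of $\bR\times\bS^{n-1}$ given by $t=\vartheta(s)$ and $y=r(s)\omega$, where $r$ is non-constant and
\begin{equation}\label{eqn:otsuki}
\dot r^2=r^2(1-r^2)-\tau^2r^{4-2n},\qquad \dot\vartheta=\frac{\tau r^{2-n}}{1-r^2},\qquad r(0)=\ve,\quad\vartheta(0)=0.
\end{equation}
Its metric is $r^2(ds^2+d\omega^2)$, and $|A|^2=n(n-1)\tau^2r^{-2n}$. It resembles a chain of equators joined by catenoidal necks of radius $\ve$. Since $n\geq3$, we have $|\vartheta|\leq C\ve$ on the component of $\{r\leq\frac12\}$ containing $s=0$.

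We call $\operatorname{span}(\va,\vb)$ the \emph{axis} of $O_p$. The integral of $x\wedge r^{-1}\partial_s$ over any cross-section equals $\varpi\,\xi(p)$, where
\[
\xi(p):=\tau\,\va\wedge\vb
\]
is the \emph{flux}. The function $r$ is periodic, and $\vartheta$ increases by an angle $\Theta(\tau)$ in each period. The function $\Theta$ is real analytic. It is not constant, since it tends to $\pi$ as $\tau\to0$ and to $\sqrt2\,\pi$ at the Clifford hypersurface, which is the other end of the family.

The functions $b:=\tau r^{1-n}$ and $c:=\dot r/r$ satisfy
\begin{equation}\label{eqn:system}
\dot r=rc,\qquad \dot b=-(n-1)bc,\qquad \dot c=(n-1)b^2-r^2,\qquad r^2+b^2+c^2=1 .
\end{equation}
This system does not involve $\tau$, so $O_p$ has uniformly bounded geometry at the scale $r$.

\subsection{The Jacobi equation on an end}

The mean curvature of the normal graph of $r\phi$ over $O_p$, multiplied by $r$, equals $\cL\phi+Q(\phi)$, where
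\[
\cL\phi=r(\Delta+n+|A|^2)(r\phi)=\ddot\phi+nc\dot\phi+\Delta_\omega\phi+(n-1)(1+nb^2)\phi .
\]
Here $Q$ is a smooth function of the two-jet of $\phi$ that vanishes to second order, with bounds independent of $\tau$. Given $s_0\in\bR$, we set $\beta:=\frac{n+1}2$ and
\[
W(s):=\Bigl(\frac{r(s)}{r(s_0)}\Bigr)^{-n/2}e^{-\beta(s-s_0)},\qquad s\geq s_0 .
\]
The bound $|c|\leq1$ gives
\begin{equation}\label{eqn:weight}
W(s)\leq\min\bigl\{1,\,(r(s)/r(s_0))^{1/2}\bigr\}.
\end{equation}
Let $C^{k,\alpha}_W$ be the space with norm $\sup_{s\geq s_0}W(s)^{-1}\|\phi\|_{C^{k,\alpha}([s,s+1]\times\bS^{n-1})}$, and let $\Pi$ be the projection onto the spherical harmonics of degree at least two.

\begin{lemma}\label{lemma:linear}
There are constants $\tau_0,C>0$ such that, for all $\tau<\tau_0$ and $s_0\in\bR$, the map
\[
C^{2,\alpha}_W\longrightarrow C^{0,\alpha}_W\times\Pi\,C^{2,\alpha}(\bS^{n-1}),\qquad\phi\longmapsto(\cL\phi,\Pi\phi(s_0,\cdot)),
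\]
is an isomorphism whose inverse has norm at most $C$.
\end{lemma}
\begin{proof}
The substitution $u=r^{n/2}\phi$ turns the weight into a multiple of $e^{-\beta s}$ and the operator into
\[
\tilde\cL=\partial_s^2+\Delta_\omega+V,\qquad V=-\tfrac{(n-2)^2}4+\tfrac{n(n+2)}4r^2+\tfrac{n(3n-2)}4b^2 .
\]
Let $s_0+1\leq s_1\leq\infty$. Suppose that $e^{\beta s}u$ is bounded on $[s_0,s_1)$ and that $\Pi u=0$ at $s_0$. If $s_1$ is finite, suppose also that $u$ and $(1-\Pi)\dot u$ vanish there. We claim that
\begin{equation}\label{eqn:apriori}
\sup e^{\beta s}|u|\leq C\sup e^{\beta s}|\tilde\cL u| .
\end{equation}
If this fails along a sequence $\tau\to0$, we translate a point where the left side is nearly attained to $s=0$, normalize, and pass to a limit by elliptic estimates. We obtain a non-zero solution of $\tilde\cL u=0$ on an interval, with $|u|\leq e^{-\beta s}$ and with the above conditions at any finite endpoint. Since $r^{n-1}b=\tau\to0$, the limiting solution of~\eqref{eqn:system} has, up to translation,
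\[
(r,b)=(\operatorname{sech}s,0),\qquad(r,b)=(0,\operatorname{sech}(n-1)s),\qquad\text{or}\qquad(r,b)=(0,0).
\]
A component $u_j$ of degree $j$ solves $\ddot u_j+(V-j(j+n-2))u_j=0$, and the exponents of this equation at $\pm\infty$ are $\pm(j+\frac{n-2}2)$.

If $j\leq1$, then $u_j$ either has zero Cauchy data at the right endpoint or decays faster than $e^{-ns/2}$, so $u_j=0$. If $j\geq2$, then $j+\frac{n-2}2>\beta$. Hence $u_j$ vanishes at each finite endpoint and decays exponentially at each infinite one, and
\[
\int\dot u_j^2+(j(j+n-2)-V)u_j^2=0 .
\]
The equation for $j=1$ has a positive solution, namely $r^{n/2}$, $b^{n/(2n-2)}$, or $e^{ns/2}$ in the three cases. Therefore $\int\dot u_j^2+(n-1-V)u_j^2\geq0$, and again $u_j=0$. This contradiction proves~\eqref{eqn:apriori}.

The case $s_1=\infty$ gives injectivity. For surjectivity, we subtract an extension of the boundary data and solve on finite cylinders, using the Fredholm alternative for $\Pi u$ and the initial value problem for $(1-\Pi)u$. We then let $s_1\to\infty$ and apply the Schauder estimates.
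\end{proof}

Let $\cP$ be the manifold of triples $p=(\tau,\va,\vb)$ with $0<\tau<\tau_0$. It is identified with an open subset of $T^*\bS^{n+1}$ by $p\mapsto(\va,\tau\vb)$, and so carries the symplectic form $d\lambda$, where $\lambda=\tau\langle\vb,d\va\rangle$. For $A\in\so(n+2)$, write $\langle\xi(p),A\rangle:=\tau\langle\vb,A\va\rangle$. The invariance of $\lambda$ gives
\begin{equation}\label{eqn:moment}
d\lambda(A\cdot p,\,\cdot\,)=-d\langle\xi,A\rangle .
\end{equation}
The flux is a submersion into the manifold of non-zero simple bivectors. The kernel of $d\xi$ is spanned by the \emph{slip} $S:=(0,\vb,-\va)$, which moves $O_p$ along its own axis, and $d\lambda(S,\cdot)=-d\tau$.

Each $\dot p\in T_p\cP$ generates a Jacobi field $J_{\dot p}$ on $O_p$ of at most linear growth.

\begin{lemma}\label{lemma:wronskian}
The Wronskian $\int_{\{s\}\times\bS^{n-1}}(J_{\dot p}\,\partial_\vn J_{\dot p'}-J_{\dot p'}\,\partial_\vn J_{\dot p})$ is a fixed non-zero multiple of $d\lambda(\dot p,\dot p')$. The fields $J_{\dot p}$ are all the Jacobi fields of degrees $0$ and $1$ in $\omega$. The Floquet exponents have real part zero in these degrees, and real part of absolute value at least $\beta$ in all other degrees.
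\end{lemma}
\begin{proof}
Take a path $p_t$ through $p$ with velocity $\dot p'$, and a family of hypersurfaces equal to $O_p$ for $s\leq0$ and to $O_{p_t}$ for $s\geq1$. Differentiating~\eqref{eqn:flux} and using Green's formula shows that the Wronskian of $J_{A\cdot p}$ and $J_{\dot p'}$ is $\varpi\langle d\xi(\dot p'),A\rangle$. The vectors $A\cdot p$ span a hyperplane of $T_p\cP$, so the first claim follows from~\eqref{eqn:moment} and antisymmetry.

In particular, the fields $J_{\dot p}$ form a space of dimension $2n+2$. They have degree at most one by $O(n)$-equivariance, so they exhaust the solutions in these degrees. In each higher degree, Lemma~\ref{lemma:linear} provides a solution that is $O(e^{-\beta s})$, and the two Floquet multipliers have product one.
\end{proof}

\subsection{Hypersurfaces with Otsuki ends}

\begin{definition}
An \emph{Otsuki end with data $p\in\cP$} is the normal graph of an exponentially decaying function over $O_p|_{\{s\geq s_0\}}$ which is itself minimal. A \emph{block} is a connected immersed minimal hypersurface consisting of a compact part and finitely many Otsuki ends. It is \emph{nondegenerate} if it has no non-zero exponentially decaying Jacobi field.
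\end{definition}

Let $X$ be a finite disjoint union of blocks, with $k$ ends and data $\vp^0\in\cP^k$. A Jacobi field on $X$ is \emph{asymptotic to} $\dot\vp=(\dot p_1,\dots,\dot p_k)$ if its difference with $J_{\dot p_j}$ decays exponentially on the $j$-th end, for every $j$. We denote by $\Lambda(X)\subset T_{\vp^0}\cP^k$ the space of vectors that arise in this way. It contains the infinitesimal rotations $A\cdot\vp^0$.

In this subsection and in Section~\ref{subsec:closing}, we rescale $s$ on each end so that $r$ has period one. The space $C^{k,\alpha}_\gamma$ consists of the normal sections that are $O(e^{-\gamma s})$ in $C^{k,\alpha}$. Normal bundles of nearby immersions are identified by projection.

\begin{proposition}\label{prop:moduli}
The subspace $\Lambda(X)$ is Lagrangian. If the blocks are nondegenerate, there are $\gamma>0$, a finite-dimensional space $\cW$ of smooth compactly supported normal sections, and a smooth family of immersions $X_\vp$ for $\vp$ near $\vp^0$, with $X_{\vp^0}=X$ and the following properties.
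\begin{enumerate}[(i)]
\item The ends of $X_\vp$ have data $\vp$, and their graph functions are uniformly $O(e^{-2\gamma s})$.
\item The mean curvature of $X_\vp$ is an element $\mu(\vp)\in\cW$. The map $\mu$ is a submersion, and $\ker d\mu=\Lambda(X_\vp)$ at each of its zeros.
\item If $L_\vp$ is the linearized mean curvature operator of $X_\vp$, then $(w,h)\mapsto L_\vp w-h$ is an isomorphism $C^{2,\alpha}_\gamma\times\cW\to C^{0,\alpha}_\gamma$ with uniformly bounded inverse.
\end{enumerate}
\end{proposition}
\begin{proof}
We use the Fredholm theory of elliptic operators with asymptotically periodic ends~\cite{MPU,KMP}. In view of Lemma~\ref{lemma:wronskian}, it gives the following for the Jacobi operator $L$ of $X$ and all small $\gamma>0$. The map $L:C^{2,\alpha}_\gamma\to C^{0,\alpha}_\gamma$ is Fredholm. Its range is the $L^2$-annihilator of the space $\cK$ of Jacobi fields of growth $O(e^{\gamma s})$. Finally, each $J\in\cK$ is asymptotic to some $\dot\vp_J$.

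Choose a smooth family $\hat X_\vp$ through $X$ which is fixed on a compact set and which, far out on the $j$-th end, is the graph over $O_{p_j}$ of the original graph function. Let $v_{\dot\vp}$ be the normal part of its derivative. Green's formula and Lemma~\ref{lemma:wronskian} show that $\int\langle J,Lv_{\dot\vp}\rangle$ is a fixed non-zero multiple of the symplectic product of $\dot\vp_J$ and $\dot\vp$. Now $\dot\vp\in\Lambda(X)$ exactly when $Lv_{\dot\vp}$ lies in the range of $L$. Hence $\Lambda(X)$ equals its symplectic complement.

Suppose that the blocks are nondegenerate. Choose a space $\cW$ of smooth compactly supported sections dual to $\cK\cong\Lambda(X)$. Then $(w,h)\mapsto Lw-h$ is an isomorphism for the weights $\gamma$ and $2\gamma$. On each end, the mean curvature operator for graphs over $O_{p_j}$ has periodic coefficients that depend smoothly on $\tau_j$. The implicit function theorem with the weight $2\gamma$ therefore deforms $\hat X_\vp$ to a family $X_\vp$ with mean curvature in $\cW$, which satisfies $(i)$ and $(iii)$. Differentiating at a zero of $\mu$ gives $\ker d\mu=\Lambda(X_\vp)$. Since this kernel and $\cW$ both have half the dimension of $\cP^k$, the map $\mu$ is a submersion.
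\end{proof}

\section{Topology of the closed hypersurfaces}

\subsection{Systems of blocks}

A \emph{system} is a finite collection of blocks whose ends are paired, so that paired ends have opposite fluxes. We require the graph with one vertex for each block and one edge for each pair to be connected. The data $p=(\tau,\va,\vb)$ and $p'=(\tau',\va',\vb')$ of the two ends of an edge $e$ satisfy
\begin{equation}\label{eqn:phase}
\tau'=\tau=:\tau_e,\qquad\va'=\cos\theta_e\,\va+\sin\theta_e\,\vb,\qquad\vb'=\sin\theta_e\,\va-\cos\theta_e\,\vb
\end{equation}
for a unique \emph{phase} $\theta_e\in\bR/2\pi\mathbb Z$. Suppose that
\begin{equation}\label{eqn:closing}
\theta_e\equiv k_e\,\Theta(\tau_e)\pmod{2\pi}
\end{equation}
for a large integer $k_e$. Then $O_{p'}$ is $O_p$ traversed backwards from its $k_e$-th neck, and the two ends can be joined halfway by interpolating their graph functions. A \emph{closing} of the system is a closed immersed hypersurface obtained by deforming the blocks slightly, so that~\eqref{eqn:phase} and~\eqref{eqn:closing} hold on every edge, then joining the ends, and finally making a uniformly small normal perturbation.

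Each block that we construct is \emph{modelled on} a closed immersed hypersurface. This means that it arises from a $C^1$-small perturbation of that hypersurface by replacing disjoint small discs with Otsuki ends. Each end is $C^1$-close, at the scale $r$, to $O_p|_{\{s\geq s_0\}}$, where $s_0<0$ lies just before the first neck, and the disc it replaces is nearly flat and round.

If a block has a unit normal $\nu$, we call an end \emph{positive} when $\vb$ points to the side of $\nu$, and \emph{negative} otherwise. Equivalently, an end is positive when $\nu$ points away from the axis at its necks.

\begin{lemma}\label{lemma:topology}
Consider a system with one block modelled on $f:M\to\bS^{n+1}$ and all others modelled on equators. Let $\ell$ be the first Betti number of its graph. If $M$ is orientable, assume that unit normals are chosen so that paired ends have the same sign. Then every closing is an immersion of $M\#\ell(\bS^1\times\bS^{n-1})$.

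If moreover $f$ bounds an immersion of $\Omega$, with $\nu$ pointing outward, and all ends are positive, then every closing bounds an immersion of $\Omega\,\natural\,\ell(\bS^1\times\bD^n)$.
\end{lemma}
\begin{proof}
The closing is obtained from $M$ and several spheres by removing balls and identifying the boundary spheres through orthogonal maps. The edges of a spanning tree give back $M$, and each of the other $\ell$ edges adds a linear $\bS^{n-1}$-bundle over $\bS^1$ as a summand. If $M$ is orientable, the normals match across every edge, so these bundles are trivial. If $M$ is not orientable, connected sum with the twisted bundle gives the same manifold as connected sum with the trivial one.

Since $\dot\vartheta>0$, the hypersurface $O_p$ bounds the solid cylinder $\{(t,y):|y|\leq r(\vartheta^{-1}(t))\}$, which is immersed by the Killing chart. Cut a positive end at its first neck and cap the cut with a disc. The capped initial piece is isotopic to the disc that was removed, within a small collar of the model hypersurface. The rest of the end bounds a solid half-cylinder, attached along the cap from the outside. Thus the blocks bound $\Omega$ and hemispheres, with solid half-cylinders attached. Joining the ends turns these into one-handles. The resulting manifold is orientable because it immerses in $\bS^{n+1}$, so it is $\Omega\,\natural\,\ell(\bS^1\times\bD^n)$.
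\end{proof}

\subsection{Realizable types}

\begin{proof}[Proof of Corollary~\ref{cor:topology}, assuming Theorem~\ref{thm:alexandrov}]
Let $\Omega^{n+1}$ be a compact connected parallelizable manifold built from handles of index at most $n-1$. Its boundary is connected, and it immerses in $\bS^{n+1}$ by~\cite{Hir2}. Lawson and Michelsohn~\cite{LM} proved that, in any Riemannian manifold, a handle of codimension at least two can be attached to a strictly mean convex domain so that the result is strictly mean convex. Starting from a small ball, we obtain a strictly mean convex copy of $\Omega$ inside $\Omega$, for the pulled-back round metric. Theorem~\ref{thm:alexandrov} therefore applies to $\Omega$.

For $(i)$, every closed orientable three-manifold bounds a parallelizable four-manifold with handles of indices $0$ and $2$~\cite{Kpl}. For $(ii)$, take a regular neighborhood of a presentation complex in $\bR^{n+1}$. The complex has codimension at least three, so the boundary has the same fundamental group. For $(iii)$, take a boundary connected sum of manifolds $\bS^p\times\bD^{n+1-p}$. For $(iv)$, take $N\times[0,1]$, where $N$ is a regular neighborhood of the complex in $\bR^n$. The complex then lies in $\partial\Omega$ and is a retract of $\Omega\,\natural\,\ell(\bS^1\times\bD^n)$.
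\end{proof}

\section{Construction of the blocks}

We need two kinds of blocks: one modelled on the given immersion, with many ends, and junctions modelled on an equator, with three ends. Both come from a local operation which exchanges a disc of controlled mean curvature for an Otsuki end.

\subsection{Attaching an end}

Given a radius $\varrho$, we write $\|v\|_k$ for the $C^k$ norm of $y\mapsto\varrho^{-1}v(\varrho y)$. We let $s_0$ be the largest negative number with $r(s_0)=\varrho$, and we call $\{s_0\leq s\leq0\}$ the \emph{first sheet} of an end.

\begin{lemma}\label{lemma:attach}
There are constants $\sigma,\sigma_1,K>0$ with the following property. Let $\varrho\leq\sigma$, and let $\Sigma$ be the graph $t=v(y)$ over $\{\frac23\varrho\leq|y|\leq\frac32\varrho\}$ in the Killing chart of $(\va,\vb)$. Suppose that $\eta:=\|v\|_4+\ve/\varrho\leq\sigma$. Then there are a rotation $g$, an Otsuki end $E$ with data $(\tau,g\va,g\vb)$, and a disc $D$, with $\partial D=\partial E\subset\Sigma$. They depend continuously and $O(n)$-equivariantly on $(v,\tau)$, and satisfy the following in the chart of $(g\va,g\vb)$.
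\begin{enumerate}[(i)]
\item The end $E$ is the normal graph of $r\phi$ over $\{s\geq s_0\}$, and
\[
|g-I|+\varrho^{-1}|g\va-\va|+\|\phi\|_{C^{2,\alpha}_W}\leq K\eta .
\]
\item The disc $D$ is a graph with $\|\cdot\|_2\leq K\eta$. It agrees with the first sheet of $E$ where $|y|\geq\varrho/2$, and
\[
|\vH_D|+\varrho|\nabla\vH_D|\leq K\tau\varrho^{-n},\qquad\int_D\langle\vH_D,\partial_t\rangle=-\varpi\tau .
\]
\item Let $J_0$ be the normal component of $\partial_t$ on $E$. Let $J$ be a Jacobi field on $E$ asymptotic to $aS$, with $|J|\leq1$ on the part $r\geq\sigma_1\varrho$ of the first sheet. Then $|a|\leq K$, and $|J-aJ_0|\leq K(r/\varrho)^{3/2}$ on the whole first sheet.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Step 1: the end.}
Since $W\leq1$, the term $Q$ is uniformly quadratic as a map $C^{2,\alpha}_W\to C^{0,\alpha}_W$. By Lemma~\ref{lemma:linear}, each small $\psi\in\Pi\,C^{2,\alpha}(\bS^{n-1})$ determines a minimal graph $\phi_\psi$ with $\Pi\phi_\psi(s_0)=\psi$ and $\|\phi_\psi\|\leq C\|\psi\|$. The remaining boundary values $N(\psi):=(1-\Pi)\phi_\psi(s_0)$ satisfy $N(0)=0$ and $dN(0)=0$, with uniformly bounded second derivative.

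For $\zeta=(\zeta_0,\zeta')\in\bR\times\bR^n$, let $g_\zeta$ be the exponential of the skew map
\[
\va\mapsto\varrho\zeta_0\vb,\qquad y\mapsto\langle\zeta',y\rangle\vb,\qquad\vb\mapsto-\varrho\zeta_0\va-\zeta'.
\]
The normal geodesics of $O_{(\tau,\va,\vb)}$ along $\{s=s_0\}$ meet $g_\zeta^{-1}\Sigma$ at signed distance $\varrho\,\varphi_\zeta(\omega)$, and $\|\varphi_0\|_{C^{2,\alpha}}\leq C\eta$. Dilate the chart by $\varrho^{-1}$ and let $\varrho,\eta\to0$. The map $\zeta\mapsto\varphi_\zeta\in C^{2,\alpha}(\bS^{n-1})$ then converges in $C^1$ to its analogue for a Euclidean hyperplane, which is $-\zeta_0-\langle\zeta',\omega\rangle+O(|\zeta|^2)$. For small $\sigma$, the equation
\[
(1-\Pi)\varphi_\zeta=N(\Pi\varphi_\zeta)
\]
therefore has a unique small solution, and $|\zeta|\leq C\eta$. We take $g=g_\zeta$, and we let $E$ be the image under $g$ of the graph with $\psi=\Pi\varphi_\zeta$. Then $\partial E\subset\Sigma$ and $(i)$ holds.

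\smallskip\noindent\textbf{Step 2: the disc.}
In the new chart, the area integrand of a graph $t=w(y)$ does not depend on $t$. The minimal surface operator thus has the form $\mathcal Mw=\operatorname{div}\mathbf A(y,Dw)$, and it is uniformly elliptic for bounded gradients. The boundary $\partial E$ lies over the boundary of a domain $B'$ which, after dilation, is $C^{2,\alpha}$-close to the unit ball. By the implicit function theorem, it spans a minimal graph $w_0$ over $B'$ with $\|w_0\|_2\leq C\eta$.

Over $B'\cap\{|y|\geq2\ve\}$, the first sheet of $E$ is a graph $w_1$ with $|Dw_1|+|y||D^2w_1|\leq C$. Cut it off to a constant in the shell $2\ve\leq|y|\leq3\ve$. We obtain a function $\tilde w_1$ on $B'$ with bounded gradient, for which $\mathcal M\tilde w_1$ is supported in $\{|y|\leq3\ve\}$ and has $L^1$ norm at most $C\ve^{n-1}\leq C\tau$. The difference $\tilde w_1-w_0$ vanishes on $\partial B'$ and solves a uniformly elliptic linear equation in divergence form, with source $\mathcal M\tilde w_1$. The Green's function of this equation is at most $C|y-y'|^{2-n}$ by~\cite{LSW}. Hence
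\[
|w_1-w_0|\leq C\tau|y|^{2-n}\qquad\text{for }|y|\geq6\ve .
\]
Interior estimates give $|D^j(w_1-w_0)|\leq C\tau\varrho^{2-n-j}$ for $j\leq3$ and $\varrho/4\leq|y|\leq\varrho/2$. Let $\chi$ be a radial cutoff rising from $0$ to $1$ across this annulus, and let $D$ be the graph of $w_0+\chi(w_1-w_0)$. The bounds in $(ii)$ follow from $\mathcal Mw_0=0$. The integral identity follows by applying~\eqref{eqn:flux} to $D$ and to $E$, which agree near their common boundary.

\smallskip\noindent\textbf{Step 3: Jacobi fields.}
The field $J-aJ_0$ decays exponentially. It corresponds to a solution $\dot\phi$ of $\cL\dot\phi=-dQ(\phi)\dot\phi$, whose right side is $O(W)$. By Lemmas~\ref{lemma:linear} and~\ref{lemma:wronskian}, we then have $\dot\phi=O(W)$. Apply Lemma~\ref{lemma:linear} on $\{s\geq s_0+\frac12\}$, absorb the term $dQ(\phi)\dot\phi$, and bound the boundary data by interior estimates. In view of~\eqref{eqn:weight}, we obtain on the first sheet
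\[
|J-aJ_0|\leq C(r/\varrho)^{3/2}\sup_{s\leq s_0+1}|J-aJ_0|\leq C(r/\varrho)^{3/2}(1+|a|),
\]
provided that $\sigma_1\leq e^{-1}$. Fix $\sigma_1$ so that also $C\sigma_1^{3/2}\leq\frac14$. For small $\sigma$, we have $|J_0|\geq\frac12$ at $r=\sigma_1\varrho$. Evaluating there gives $\frac12|a|-1\leq\frac14(1+|a|)$, so $|a|\leq5$.
\end{proof}

For an immersion $f$ and a small section $u$ of its normal bundle, let $f_u:=\exp_fu$. We denote by $\cH(u)$ the negative gradient of $u\mapsto\operatorname{Area}(f_u)$ with respect to the volume form of $f$. It vanishes exactly where $f_u$ is minimal, and $\cH(0)=\vH$. The operator $\cH$ has divergence form, so it is a smooth map from a neighborhood of $0$ in $C^{1,\alpha}$ to the space $C^{-1,\alpha}$ of distributions $\operatorname{div}Y+h$ with $Y,h\in C^{0,\alpha}$. On a small domain, a $C^1$-small section $u$ is determined by $\cH(u)$ and its boundary values. Indeed, the linear equation for the difference of two such sections is coercive by the Poincar\'e inequality.

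\subsection{The block modelled on an immersion}

A \emph{normal plane} of $f$ is a plane spanned by a point $f(q)$ and a normal vector at $q$.

\begin{proposition}\label{prop:core}
Let $f:M\to\bS^{n+1}$ be an immersion of a closed connected $n$-manifold. For every small $\delta>0$, there is a block $X_\delta$ modelled on $f$ with the following properties, where $C$ is independent of $\delta$.
\begin{enumerate}[(i)]
\item Each end has $C^{-1}\delta^n\leq\tau\leq C\delta^n$, and its axis is within $o(1)$ of a normal plane as $\delta\to0$.
\item A Jacobi field that is asymptotic to a multiple of the slip on one end, and decays exponentially on all the others, vanishes. In particular, $X_\delta$ is nondegenerate.
\item Given $\eta>0$, if $\delta$ is small then $X_\delta$ is $\eta$-close to $f$ in $C^1$ outside disjoint balls whose diameters and total volume are less than $\eta$.
\item If $f$ has a unit normal $\nu$ with $\langle\vH,\nu\rangle<0$, then all ends are positive.
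\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{Step 1: concentrating the mean curvature.}
Let $U_i$ be the Voronoi cells of a maximal $\delta$-separated subset of $M$, and let $\nu_i$ be a unit normal on $U_i$. Each cell contains a ball of radius $\delta/2$ and has diameter at most $2\delta$. Set $\varrho:=\delta/20$, and mark two points $q_i^\pm$ so that the balls $B(q_i^\pm,2\varrho)$ are disjoint and lie in $U_i$. For $q=q_i^\pm$, we write $\nu_q:=\pm\nu_i$.

The operator $d\cH(0)$ is the Laplacian plus a potential, so we can fix a constant $C_0$ for which $d\cH(0)-C_0:C^{1,\alpha}\to C^{-1,\alpha}$ is invertible. Let $C_1:=1+\sup|\vH|$, and define the masses
\[
m_{q_i^+}(u):=C_1|U_i|-\int_{U_i}\langle\vH+C_0u,\nu_i\rangle,\qquad m_{q_i^-}(u):=C_1|U_i| .
\]
In case $(iv)$, we instead take $\nu_i=\nu$ and $C_1=0$, and we omit the points $q_i^-$. For small $u$, all masses are positive and comparable to $\delta^n$.

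Let $\mathcal B$ be the closed convex set of families $(\kappa_q,h_q)$, indexed by the marked points, where $\kappa_q\in[\frac12,2]$ and $h_q\in C^0(M)$ satisfies
\[
\operatorname{supp}h_q\subset\bar B(q,\tfrac35\varrho),\qquad\int h_q=1,\qquad|h_q|\leq4K\varpi^{-1}\varrho^{-n}.
\]
Given an element of $\mathcal B$, we consider the equation
\begin{equation}\label{eqn:cloud}
\cH(u)=-\sum_qm_q(u)\,h_q\,\nu_q .
\end{equation}
Write the right side as $\vH+C_0u+\mathcal E(u)$. The map $\mathcal E$ is affine, it satisfies $\|\mathcal E(u)\|_\infty\leq C(1+\|u\|_\infty)$, and $\langle\mathcal E(u),\nu_i\rangle$ has integral zero on every cell. A bounded sequence with the last property tends weakly to zero as $\delta\to0$, and $L^\infty$ embeds compactly in $C^{-1,\alpha}$. Consequently,
\[
\|\mathcal E(u)\|_{C^{-1,\alpha}}\leq o(1)\,(1+\|u\|_\infty)
\]
uniformly on $\mathcal B$. By the contraction principle,~\eqref{eqn:cloud} has a unique small solution $u$. It depends continuously on the element of $\mathcal B$, and $\|u\|_{C^{1,\alpha}}=o(1)$.

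\smallskip\noindent\textbf{Step 2: the fixed point.}
At a marked point $q$, let $\va=f_u(q)$, and let $\vb$ be the unit normal of $f_u$ close to $\nu_q$. In the Killing chart of $(\va,\vb)$, the immersion $f_u$ is locally a graph $v$ with $v(0)=0$ and $|Dv|\leq C|y|^\alpha$. It is minimal on $B(q,2\varrho)\setminus\bar B(q,\frac35\varrho)$, so interior estimates give $\|v\|_4\leq C\varrho^\alpha$ on the annulus of Lemma~\ref{lemma:attach}.

We apply that lemma with $\tau_q:=\kappa_qm_q(u)/\varpi$. Since $\ve/\varrho\leq C\delta^{1/(n-1)}$, its parameter $\eta$ tends to zero. The resulting disc $D_q$ is the graph of a $C^1$-small normal section $\bar u_q$ over a domain close to $B(q,\varrho)$, and $\bar u_q=u$ on the boundary of this domain. Write $\cH(\bar u_q)=-\Phi_q\nu_q$. The function $\Phi_q$ is the scalar mean curvature of $D_q$ multiplied by the volume density of Fermi coordinates, which is $1+o(1)$. By Lemma~\ref{lemma:attach}$(ii)$, it is supported in $B(q,\frac35\varrho)$ and satisfies
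\[
|\Phi_q|+\varrho|\nabla\Phi_q|\leq2K\tau_q\varrho^{-n},\qquad I_q:=\int\Phi_q=(1+o(1))\,\varpi\tau_q .
\]
Thus $(\kappa_q,h_q)\mapsto(\varpi\tau_q/I_q,\Phi_q/I_q)$ is a continuous compact map of $\mathcal B$ into itself, and Schauder's theorem gives a fixed point.

At the fixed point, $I_q=m_q(u)$ and $\Phi_q=m_q(u)h_q$. Hence $\cH(u)=\cH(\bar u_q)$ on the domain of $\bar u_q$, and so $u=\bar u_q$ there. The immersion $f_u$ therefore contains the discs $D_q$ and is minimal elsewhere. Replacing each disc by its end gives a smooth block $X_\delta$, which satisfies $(i)$ and $(iv)$. For $(iii)$, we use the balls $B(q,\sigma'\varrho)$ with $\sigma'$ small and fixed. Their total volume is $O((\sigma')^n)$, and outside them the slopes of the first sheets tend to zero.

\smallskip\noindent\textbf{Step 3: Jacobi fields.}
Suppose that $(ii)$ fails for fields $J$ along a sequence $\delta\to0$. Truncate each end at the sphere $r=\sigma_1\varrho$ of its first sheet. By unique continuation, we may normalize $\max|J|=1$ on the truncated block. By Lemma~\ref{lemma:attach}$(iii)$, the field $J$ is uniformly bounded on all first sheets, and $|J|\leq K(r/\varrho)^{3/2}$ on all but one of them.

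Dilate by $\varrho^{-1}$ around a point where the maximum is attained. A subsequence converges to a non-zero bounded harmonic function on $\bR^n\setminus Z$, where $Z$ is the infinite discrete set of limits of marked points. This function extends across $Z$, so it is constant. It also vanishes at all points of $Z$ but one, which is a contradiction.
\end{proof}

\subsection{The junctions}

\begin{proposition}\label{prop:junction}
Let $\mathcal T$ be a compact set of triples of positive numbers satisfying the strict triangle inequalities. The following holds for all sufficiently small $t>0$. Let $\xi_1,\xi_2,\xi_3$ be simple bivectors with sum zero whose norms form a triple in $t\,\mathcal T$. Then there is a nondegenerate block $T$, modelled on an equator, with three ends of fluxes $\xi_j$ and of any prescribed signs. Every element of $\Lambda(T)$ with $\dot\tau_1=\dot\tau_2=\dot\tau_3=0$ is an infinitesimal rotation.
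\end{proposition}
\begin{proof}
Since $\xi_1+\xi_2$ is simple, we have $\xi_1\wedge\xi_2=0$. Hence $\xi_j=z\wedge F_j$ for a unit vector $z$ and the sides $F_j\perp z$ of a triangle. Such a triple is determined up to $O(n+2)$ by the norms $\tau_j=|\xi_j|$. The fluxes of any block sum to zero by~\eqref{eqn:flux}, so it suffices to realize the numbers $\tau_j$ and the signs $\varsigma_j$.

\smallskip\noindent\textbf{Step 1: existence.}
Fix an equator $\bS^n$ with a unit normal $\nu$, and a plane $\bR^2\subset\bR^{n+1}$. We work with objects invariant under the group $O(n-1)$ that fixes this plane. Let $w_1,w_2,w_3$ be unit vectors in the plane, with $w_1$ fixed and $w_2,w_3$ described by their angles $\mathbf w\in\bR^2$. The map
\[
G(\mathbf w):=t^{-1}\sum_j\tau_jw_j
\]
has a zero $\mathbf w^*$ at which the $w_j$ are pairwise independent. Its differential there is invertible, uniformly over $\mathcal T$. We restrict $\mathbf w$ to a small closed disc around $\mathbf w^*$ and set $q_j:=\varsigma_jw_j$. We then fix $\varrho$ small compared with this disc, and take $t$ small compared with $\varrho$.

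Consider continuous functions $\Phi_j$ supported in $\bar B(q_j,\frac35\varrho)$, with
\[
|\Phi_j|\leq2K\tau_j\varrho^{-n},\qquad\Bigl|\int\Phi_j-\varpi\tau_j\Bigr|\leq\varrho\tau_j .
\]
Identifying these balls by rotations of the plane, we regard the tuples $(\mathbf w,\Phi_1,\Phi_2,\Phi_3)$ as a closed convex set. The kernel of $d\cH(0)=\Delta+n$ consists of the linear functions. Hence there are a unique small function $u$ orthogonal to them, and a unique small $\mathbf c\in\bR^2$, with
\[
\cH(u\nu)=\Bigl(\langle\mathbf c,x\rangle-\sum_j\varsigma_j\Phi_j\Bigr)\nu,\qquad\|u\|_{C^{1,\alpha}}+|\mathbf c|\leq C(\varrho)\,t .
\]
Testing this equation against linear functions gives $\mathbf c=c_nt\,(G(\mathbf w)+O(\varrho))$, with $c_n>0$.

Apply Lemma~\ref{lemma:attach} at $q_j$, with parameter $\tau_j$ and with $\vb$ close to $\varsigma_j\nu$. As in Proposition~\ref{prop:core}, the discs define new functions $\Phi_j'$ with a Lipschitz bound and with $\int\Phi'_j=(1+O(\varrho^2)+o(1))\varpi\tau_j$ as $t\to0$. The map
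\[
(\mathbf w,\Phi_j)\longmapsto\bigl(\mathbf w-(c_nt)^{-1}dG(\mathbf w^*)^{-1}\mathbf c,\ \Phi_j'\bigr)
\]
is thus a continuous compact self-map of our convex set. At a fixed point, $\mathbf c=0$ and the graph of $u$ contains the three discs. Replacing them by their ends gives $T$.

\smallskip\noindent\textbf{Step 2: fields asymptotic to slips.}
We claim that, for small $t$, a Jacobi field asymptotic to $(a_1S,a_2S,a_3S)$ vanishes. Otherwise, normalize it as in Proposition~\ref{prop:core} and let $t\to0$ with $\varrho$ fixed. By Lemma~\ref{lemma:attach}$(iii)$, we obtain in the limit a non-zero solution of $(\Delta+n)J=0$ on $\bS^n\setminus\{q_1,q_2,q_3\}$, with
\[
J=a_j'\langle q_j,x\rangle+O(|x-q_j|^{3/2})\qquad\text{near }q_j
\]
for some constants $a_j'$. The singularities are removable, so $J$ is a linear function with critical points at $q_1$ and $q_2$. Since these vectors are independent, $J=0$. This proves the claim, and in particular $T$ is nondegenerate.

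\smallskip\noindent\textbf{Step 3: variations of the flux.}
Let $\dot\vp\in\Lambda(T)$ have $\dot\tau_j=0$ for all $j$. Since $\Lambda(T)$ is Lagrangian and contains the rotations,~\eqref{eqn:moment} gives $\sum\dot\xi_j=0$. The tangent spaces to the simple bivectors at the $\xi_j$ each have dimension $2n+1$. Their sum is $\operatorname{span}(z,F_1,F_2)\wedge\bR^{n+2}$, which has dimension $3n$. The tangent triples with sum zero therefore form a space of dimension $3n+3$. The three side lengths of a triangle vary independently, so those with $\dot\tau_j=0$ form a subspace of dimension $3n$.

The stabilizer of $(\xi_1,\xi_2,\xi_3)$ in $\so(n+2)$ is $\so(n-1)$, so its orbit also has dimension $3n$. After subtracting a rotation from $\dot\vp$, we may thus assume that every $\dot\xi_j$ vanishes. Each $\dot p_j$ is then a multiple of the slip, and Step 2 gives $\dot\vp=0$.
\end{proof}

\section{Closed minimal hypersurfaces}

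Consider a system with $m$ edges and data $\vp^0\in\cP^{2m}$, and let $\Lambda$ be the product of the spaces $\Lambda(X)$ over its blocks. Let $\cR\subset T_{\vp^0}\cP^{2m}$ consist of the variations that move the two ends of each edge by a common infinitesimal rotation, which may depend on the edge. Let $S_e$ be the slip of one end of the edge $e$; note that $S_e\notin\cR$.

\begin{definition}
The system is \emph{rigid} if, for every edge $e$, the space $\Lambda\cap(\cR+\bR S_e)$ consists only of the global rotations $A\cdot\vp^0$.
\end{definition}

\subsection{The balancing network}

\begin{proposition}\label{prop:network}
Let $\delta$ be small. For every sufficiently large $\ell$, the block $X_\delta$ can be completed by junctions to a rigid system whose axes span $\bR^{n+2}$ and whose graph has first Betti number $\ell$. The signs of the ends of the junctions may be prescribed.
\end{proposition}
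\begin{proof}
Let $t:=\delta^n$, and let $\xi_1,\dots,\xi_N$ be the fluxes of $X_\delta$, so that $\sum\xi_i=0$. All constants below are independent of $\delta$ and $\ell$.

\smallskip\noindent\textbf{Step 1: a framework in equilibrium.}
The normal planes of $f$ form a compact null set in the Grassmannian of planes, which has dimension $2n$. We may therefore fix an orthonormal basis $z_1,\dots,z_{n+2}$ and unit vectors $z_a'\perp z_a$, not parallel to any basis vector, such that no plane $P_a:=\operatorname{span}(z_a,z'_a)$ is a normal plane. By compactness and Proposition~\ref{prop:core}$(i)$, the axis of $\xi_i$ contains a unit vector $x_i$ whose distance from all the $P_a$ is bounded below. Write $-\xi_i=x_i\wedge y_i$ with $y_i\perp x_i$.

The \emph{joints} of the framework are the vectors $x_i$ and $z_a$, regarded as distinct even if some of them coincide. A \emph{bar} with stress $w$ between joints $z$ and $\hat z$ exerts at $z$ the force $F\perp z$ defined by $z\wedge F=w\,z\wedge\hat z$, and symmetrically at $\hat z$. We join $x_i$ to $z_a$ with stress $-\langle y_i,z_a\rangle$. For $a\neq a'$, we join $z_a$ to $z_{a'}$ with stress
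\[
\sum_i\langle y_i,z_a\rangle\langle x_i,z_{a'}\rangle,
\]
which is symmetric in $a$ and $a'$ because $\sum x_i\wedge y_i=0$. We also apply the \emph{external} force $y_i$ at $x_i$. The forces at every joint now sum to zero.

For $j\geq2$, every number in $[-3jt,3jt]$ is a sum of $j$ numbers with absolute values in $[t,3t]$. We use this to replace each bar by at least two parallel bars with stresses of this size and the same total stress. All forces are then comparable to $t$. The total number $B$ of bars can be any sufficiently large integer.

\smallskip\noindent\textbf{Step 2: resolving the joints.}
Let $F_1,\dots,F_k$ be the forces at a joint $z$. There is a unit vector $z'\perp z$ whose angles with all the lines $\bR F_j$ are bounded below. At $z_a$ we take $z_a'$, and at $x_i$ there are at most $n+3$ lines to avoid.

The Steinitz lemma~\cite{GS} states that vectors of length at most one in $\bR^d$ with sum zero can be ordered so that all partial sums have length at most $d$. We may thus assume that $|F_1+\dots+F_j|\leq Ct$ for all $j$. For a large constant $R$, set
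\[
G_j:=Rt\,z'-F_1-\dots-F_j,\qquad G_k=G_0 .
\]
Then $|G_j|$ is comparable to $t$, and $|G_j\wedge F_j|\geq t|F_j|$. The triples
\[
(-z\wedge G_{j-1},\ z\wedge F_j,\ z\wedge G_j)
\]
have sum zero, and their norms lie in $t\,\mathcal T$ for a fixed compact set $\mathcal T$ of nondegenerate triangles. For small $\delta$, Proposition~\ref{prop:junction} realizes them by junctions $T_1,\dots,T_k$.

We pair the third end of $T_j$ with the first end of $T_{j+1}$, cyclically. The middle ends are paired along the bars, except that the end of flux $x_i\wedge y_i$ is paired with the $i$-th end of $X_\delta$. Each joint contributes equally many vertices and cycle edges, and there are one further vertex and $B+N$ further edges. The graph is connected, so its first Betti number is $B+N$.

\smallskip\noindent\textbf{Step 3: rigidity.}
Take an element of $\Lambda\cap(\cR+\bR S_e)$. It preserves every $\tau$, so by Proposition~\ref{prop:junction} it acts on each junction $T$ as some $A_T\in\so(n+2)$. For adjacent junctions, $A_T-A_{T'}$ vanishes on the common axis. The only possible exception is the edge $e$, where it restricts to an infinitesimal rotation of that plane.

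Every axis in the cycle at $z$ contains $z$, and a cycle stays connected when one edge is removed. Hence $\dot z:=A_Tz$ is the same for all junctions at $z$. Of any two parallel bars at least one is not $e$, so $\langle\dot z,\hat z\rangle+\langle z,\dot{\hat z}\rangle=0$ whenever $z$ and $\hat z$ are joined. After subtracting a global rotation, we get $\dot z_a=0$ for all $a$. The bars at $x_i$ then give $\dot x_i=0$.

If $e$ is a cycle edge at $z$, the exceptional rotation annihilates $z$, so it vanishes. If $e$ is a bar from $T$ at $z$ to $T'$ at $\hat z$, then
\[
\langle(A_T-A_{T'})z,\hat z\rangle=\langle z,A_{T'}\hat z\rangle=0,
\]
and the rotation vanishes because $z$ and $\hat z$ are independent. So there is no exception on any edge between two junctions. In particular, $A_{T_j}F_j=0$ whenever $F_j$ comes from a bar.

In the cycle at $z$, put $\dot G_j:=A_{T_j}G_j=A_{T_{j+1}}G_j$. Then $\dot G_j=\dot G_{j-1}$ whenever $F_j$ comes from a bar. At most one force at $z$ is external, so all the $\dot G_j$ equal a single vector $\dot G$. By skew-symmetry, $\dot G$ is orthogonal to $z$ and to every bar force at $z$. These vectors span $\bR^{n+2}$, so $\dot G=0$. Thus $A_{T_j}$ annihilates $z,G_{j-1},G_j$, and the variation vanishes on every junction.

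On $X_\delta$, the variation is now zero at all ends, except for a multiple of the slip on at most one. It vanishes by Proposition~\ref{prop:core}$(ii)$.
\end{proof}

\subsection{Closing the ends}\label{subsec:closing}

\begin{proposition}\label{prop:closing}
A rigid system of nondegenerate blocks whose axes span $\bR^{n+2}$ has a minimal closing. It can be taken arbitrarily $C^2$-close to the blocks on any given compact set.
\end{proposition}
\begin{proof}
Let $X_\vp$, $\cW$ and $\mu$ be given by Proposition~\ref{prop:moduli} for the disjoint union of the blocks. We work in an arbitrarily small neighborhood of $\vp^0$.

\smallskip\noindent\textbf{Step 1: matching the fluxes.}
Let $\cQ\subset\cP^{2m}$ be the submanifold on which paired ends have opposite fluxes. It carries the functions $\tau=(\tau_e)$ and $\theta=(\theta_e)$ of~\eqref{eqn:phase}. By~\eqref{eqn:moment}, the symplectic complement of $T\cQ$ is $\cR$, which is also the kernel of $(d\tau,d\theta)$ in $T\cQ$. Substituting~\eqref{eqn:phase} gives $\lambda(p)+\lambda(p')=-\tau_e\,d\theta_e$, so the symplectic form restricts on $\cQ$ to $\sum d\theta_e\wedge d\tau_e$.

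At $\vp^0$, the codimension of $d\mu(T\cQ)$ in $\cW$ equals that of $\Lambda+T\cQ$ in $T\cP^{2m}$. This is $\dim(\Lambda\cap\cR)$, which equals $\dim\so(n+2)$ by rigidity. Define
\[
I_\vp:\cW\to{\textstyle\bigwedge^2}\bR^{n+2},\qquad I_\vp(h):=\int_{X_\vp}x\wedge h .
\]
By~\eqref{eqn:flux}, we have $I_\vp(\mu(\vp))=\varpi\sum_j\xi(p_j)$. At $\vp^0$, the differential of the right side vanishes on $T\cQ$, and it is surjective because the axes span $\bR^{n+2}$. Hence $I:=I_{\vp^0}$ is surjective, and counting dimensions gives $d\mu(T\cQ)=\ker I$.

Let $\pi$ be a projection of $\cW$ onto $\ker I$. Then $\pi\mu|_\cQ$ is a submersion, and
\begin{equation}\label{eqn:injective}
\text{every linear map close to $I$ is injective on $\ker\pi$.}
\end{equation}
It follows that $\cZ:=\{\vp\in\cQ:\pi\mu(\vp)=0\}$ is a manifold on which $\mu=0$. Its tangent space at each point is $\Lambda(X_\vp)\cap T\cQ$. By linear symplectic reduction, $(d\tau,d\theta)$ maps this space onto a Lagrangian subspace of $\bR^m\times\bR^m$.

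\smallskip\noindent\textbf{Step 2: a generic point.}
No $d\tau_e$ vanishes on $T_{\vp^0}\cZ$. Otherwise $S_e$ would lie in the symplectic complement $\Lambda+\cR$ of this space, contrary to rigidity. Since $\Theta$ is analytic and non-constant, we can choose a point $\vp^*\in\cZ$ near which $\tau|_\cZ$ has constant rank, and at which
\[
\Theta(\tau_e)\notin2\pi\mathbb Q,\qquad\Theta'(\tau_e)\neq0\qquad\text{for every edge }e .
\]
Let $Y\subset\bR^m$ be the image of $d(\tau|_\cZ)$ at $\vp^*$. The Lagrangian property shows that $d\theta$ maps the kernel of $d(\tau|_\cZ)$ onto $Y^\perp$. By the constant rank theorem, there is a submanifold of $\cQ$ through $\vp^*$, with coordinates $(h,z',z'')$ centered at $\vp^*$, such that:
\begin{itemize}
\item $h=\pi\mu$ ranges over a neighborhood of $0$ in $\ker I$;
\item $\tau(0,z',z'')$ is independent of $z''$;
\item at the origin, $\partial_{z'}\tau$ is an isomorphism onto $Y$ and $\partial_{z''}\theta$ is an isomorphism onto $Y^\perp$.
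\end{itemize}

\smallskip\noindent\textbf{Step 3: matching the phases.}
For a diagonal matrix $D$, the condition $DY\oplus Y^\perp=\bR^m$ is the non-vanishing of a polynomial, and it holds for the identity. We may therefore fix numbers $d_e>0$ such that it holds for $D=\operatorname{diag}(d_e\Theta'(\tau_e(\vp^*)))$. The orbits of an irrational rotation are dense, so as $k\to\infty$ we can choose integers
\[
k_e=d_ek+o(k)\qquad\text{with}\qquad k_e\Theta(\tau_e(\vp^*))\longrightarrow\theta_e(\vp^*)\pmod{2\pi}.
\]
Put $z'=\zeta/k$, and let $|h|\leq k^{-2}$. Since $\partial_{z''}\tau=O(|h|)$, the maps $(\zeta,z'')\mapsto(\theta_e-k_e\Theta(\tau_e))_e$ converge modulo $2\pi$, in $C^1$ and uniformly in $h$, to
\[
(\zeta,z'')\longmapsto\theta(0,0,z'')-\theta(0,0,0)-D\,\partial_{z'}\tau(0)\,\zeta .
\]
This map vanishes at the origin and has invertible differential there. For large $k$, the implicit function theorem gives points $\vp_k(h)\in\cQ$ that satisfy~\eqref{eqn:closing} on every edge, with $\pi\mu(\vp_k(h))=h$. They depend continuously on $h$ for $|h|\leq k^{-2}$, and they tend to $\vp^*$.

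\smallskip\noindent\textbf{Step 4: gluing.}
Let $\vp=\vp_k(h)$. The two ends of $X_\vp$ on the edge $e$ are graphs over the same Otsuki hypersurface, with coordinates $s$ and $s'=k_e-s$. Interpolating the graph functions on $|s-k_e/2|\leq1$ gives a closed immersion $X^k_\vp$ of uniformly bounded geometry. We use H\"older norms on it with the weight $e^{\gamma\min(s,s')}$ along each edge. The graph functions decay at the rate $2\gamma$, so the mean curvature of $X^k_\vp$ differs from $\mu(\vp)$ by $O(e^{-ck})$ in this norm, for some $c>0$.

Let $L^k$ be the linearized operator of $X^k_\vp$. We claim that $(w,h')\mapsto L^kw-h'$, with $h'\in\cW$, has a uniformly bounded right inverse. Given a source, split it at the middle of each edge, and solve on $X_\vp$ by Proposition~\ref{prop:moduli}$(iii)$. Cut off the solution near $s=3k_e/4$ on each end, and transplant it to $X^k_\vp$. On its support, the coefficients of $L^k$ and $L_\vp$ differ by $O(e^{-\gamma k_e/2})$. The cutoff creates an error of size $e^{-3\gamma k_e/4}$ at a place where the weight is $e^{\gamma k_e/4}$. This defines a right inverse up to an error of norm $O(e^{-ck})$, and a Neumann series proves the claim.

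The weight is at least one, so the nonlinear terms are uniformly quadratic. The contraction principle now gives a normal perturbation of $X^k_\vp$, of size $O(e^{-ck})$, whose mean curvature is an element $\mu^k(h)\in\cW$. It depends continuously on $h$, and
\[
\pi\mu^k(h)=h+O(e^{-ck}).
\]
For large $k$, Brouwer's theorem provides $h$ with $|h|\leq k^{-2}$ and $\mu^k(h)\in\ker\pi$. The hypersurface is closed, so~\eqref{eqn:flux} gives $\int x\wedge\mu^k(h)=0$. By~\eqref{eqn:injective}, we conclude that $\mu^k(h)=0$. The closing is therefore minimal, and it is smooth by elliptic regularity.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:alexandrov}]
Fix a small $\delta$, and let $X_\delta$ be the block of Proposition~\ref{prop:core}. For every large $\ell$, Proposition~\ref{prop:network} completes it to a rigid system whose graph has first Betti number $\ell$. If $M$ is orientable, we fix a unit normal and take a junction end to be negative exactly when it is paired with a negative end of $X_\delta$. Proposition~\ref{prop:closing} gives a minimal closing, and by Lemma~\ref{lemma:topology} it is an immersion of $M\#\ell(\bS^1\times\bS^{n-1})$. It approximates $f$ as required by Proposition~\ref{prop:core}$(iii)$. This proves Theorem~\ref{thm:main}.

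If $f$ is the boundary of a strictly mean convex immersion of $\Omega$, then all ends are positive by Proposition~\ref{prop:core}$(iv)$. Theorem~\ref{thm:alexandrov} follows from the second part of Lemma~\ref{lemma:topology}.
\end{proof}

\end{document}
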